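# Composing with majority: a superquadratic lower bound for arithmetic formulas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the multilinear polynomial that looks up a table $y$ at an address given by logarithmically many majorities:

$$\sum_{S\subseteq[r]} y_S\prod_{i\in S}\mathrm{Maj}(x^i).$$

We prove that its arithmetic formulas over $\mathbb F_2$, and hence over $\mathbb Z$, have size $\Omega(n^{2+\varepsilon})$, where $n$ is the number of variables and $\varepsilon>0$ is an absolute constant. Depth and intermediate degrees are unrestricted. To our knowledge, no superquadratic formula lower bound was known for an explicit multilinear polynomial over any field or over $\mathbb Z$.

The proof bounds the number of inner functions in a composition even when each of them is large enough to read the whole input. It rests on a new structural property of Boolean formulas, which we derive from the geometry of the space of filtrations of a vector space.

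## 1 Introduction

A formula of size $L$ can be written as a composition $h(g_1,\dots,g_t)$ of $t=O(L/k)$ formulas of size about $k$. Each $g_j$ depends on at most about $k$ variables. So lower bounds on *composition complexity*, the number of $k$-local inner functions that a function needs [HR15, LRT22], give lower bounds on formula size.

This route ends at $n^2$. There is always a composition with $t=n$, and locality is no restriction once $k\ge n$. To go further, we need a weakness of inner formulas that survives when they can read every variable many times.

### 1.1 This work

An *arithmetic formula* is a binary tree whose gates are $+$ and $\times$ and whose leaves are variables or constants. Its *size* is its number of leaves.

**Definition 1 (majority lookup).** Let $m=2^r-1$, let $x^1,\dots,x^r$ be disjoint blocks of $m$ variables, and let $e_j$ be the elementary symmetric polynomial of degree $j$. Set

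$$\mathsf{ML}(x,y)=\sum_{S\subseteq[r]}y_S\prod_{i\in S}e_{2^{r-1}}(x^i).$$

This polynomial has $n=rm+2^r$ variables. It is multilinear, has $0/1$ coefficients, and has polynomial-size circuits. By Lucas's theorem, $e_{2^{r-1}}$ computes majority on $\{0,1\}^m$ modulo 2.

**Theorem 2 (main theorem).** *There is an $\varepsilon>0$ such that every arithmetic formula for $\mathsf{ML}$ over $\mathbb F_2$ or $\mathbb Z$ has size $\Omega(n^{2+\varepsilon})$. More generally, the bound holds for every polynomial $\Phi$ over $\mathbb F_2$ such that*

$$\frac{\partial\Phi}{\partial y_S}(x,0)=\prod_{i\in S}\mathrm{Maj}(x^i)\qquad\text{for all }S\subseteq[r]\text{ and }x\in\{0,1\}^{rm}.$$

### 1.2 Motivation and implications

**The quadratic barrier.** Nechiporuk's method [Nec66] and its algebraic counterpart due to Kalorkoti [Kal85] give bounds of order $n^2/\log n$ for multilinear polynomials. Chatterjee, Kumar, She and Volk [CKSV22] reached $\Omega(n^2)$ for elementary symmetric polynomials in characteristic zero or large characteristic. Theorem 2 passes these bounds by a polynomial factor. Multilinearity matters here, since large individual degrees force large formulas for trivial reasons.

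**Majority versus parity.** Lecomte, Ramakrishnan and Tan [LRT22] called for measures under which majority is harder than parity, hoping to break the $2^{\Omega(\sqrt n)}$ barrier for depth-3 circuits. Majority turned out to be too easy for that purpose [LR26], and that barrier was broken with other functions [Ope26, LZ26]. Theorem 2 carries out the same idea for formulas. With parities in place of majorities, Horner's rule computes the lookup polynomial in size $O(n^2)$.

**Boolean formulas.** A formula over the full binary basis is an arithmetic formula over $\mathbb F_2$, up to a constant factor in size. So Theorem 2 covers Boolean formulas for $\mathsf{ML}$ whose formal polynomial is multilinear in $y$, however they treat $x$.

**What we do not prove.** We do not beat Nechiporuk's bound for unrestricted Boolean formulas, and we do not treat other fields. The proof uses compactness and gives no numerical value of $\varepsilon$.

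### 1.3 Our techniques

**From one output to many.** As in [LRT22], we look for a multi-output function hidden inside the given one. Ours is the gradient in $y$. We multiply its entries by a fixed space $V_0$ of low-degree functions on the cube and take the dimension of the span. The chain rule makes this dimension subadditive under composition.

**Jumps.** Multiplication by majority raises the degree of many polynomials by about $\sqrt m$. We call such increases *jumps*. An arbitrary function of $L$ inputs with bounded jumps has typical jumps $O(\sqrt L)$. Our key lemma improves this to $L^{1/2-\Omega(1)}$ for formulas. Hence inner formulas of size $m^{1+\Omega(1)}$ barely enlarge $V_0$.

**Rigidity.** Degree functions on a vector space form a nonpositively curved metric space. If the $\sqrt L$ bound were tight for formulas, disjoint subformulas would span Euclidean boxes in a limit of these spaces. Their jumps would then be mixtures of independent Gaussians. But a tight product gate forces its two inputs to have jumps of equal magnitude wherever both are nonzero. We turn this conflict into the key lemma.

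### 1.4 Related work

**Lookup functions.** Composing a table with hard address bits is Andreev's idea [And87]. Gál, Tal and Trejo Nuñez [GTT19] used majority as the address function against De Morgan formulas.

**Dimension arguments.** Our measure is a version of Kayal's shifted partial derivatives [Kay12], evaluated on a finite set in the spirit of Grigoriev and Karpinski [GK98]. The property of majority that we use goes back to Razborov and Smolensky [Raz87, Smo93]. Majorities on disjoint blocks also underlie the recent correlation bounds of [CHL+26].

**Geometry.** The space of degree functions and its retractions are classical in the theory of buildings; see [BE21]. Our square-root law is in the spirit of Enflo's metric type. Deriving a polynomial saving from an arbitrary one by submultiplicativity follows Pisier's argument for Banach spaces.

## 2 Preliminaries

Throughout, $C$ denotes an absolute constant that may change from line to line.

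### 2.1 Formulas as compositions

Regard the leaves of a formula $G$ as distinct indeterminates. The derivative of $G$ at a leaf is the product of the other inputs of the $\times$ gates above that leaf. It is a formula of size at most $|G|$.

A path in a formula computes a map $u\mapsto Au+B$ of the value $u$ at its bottom. Here $A$ is the product of the side inputs of its $\times$ gates, and $B$ is obtained by setting $u=0$.

**Lemma 3 (cutting).** *Let $1\le k\le|G|$. As a polynomial in its leaves, $G=h(G_1,\dots,G_t)$, where $h$ is a formula with $t=O(|G|/k)$ leaves and each $G_j$ has size at most $k+1$.*

*Proof.* Call a node heavy if it has more than $k$ leaves. There are $O(|G|/k)$ heavy gates with zero or two heavy children. The other heavy gates form $O(|G|/k)$ paths. Cut these greedily into segments with at most $k$ side leaves. Two consecutive segments together have more than $k$, so there are $O(|G|/k)$ segments. Replace each by $Au+B$. ∎

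### 2.2 Degree functions

Let $\mathbb K$ be the algebraic closure of $\mathbb F_2$, and let $M$ be a finite-dimensional $\mathbb K$-vector space.

**Definition 4 (degree function).** A *degree function* is a map $P:M\to\mathbb R\cup\{-\infty\}$ of the form $P(\sum c_jb_j)=\max_{c_j\ne0}P(b_j)$, where $(b_j)$ is a basis and the $P(b_j)$ are real. Such a basis is *adapted* to $P$. We write $P_t=\{v:P(v)\le t\}$ and $\operatorname{vol}P=\sum_jP(b_j)$.

Any two degree functions $P,Q$ have a common adapted basis [BE21, Section 1]. The pairs $(P(b_j),Q(b_j))$ are determined up to order by the numbers $\dim(P_s\cap Q_t)$. Let $\langle P-Q\rangle$ be the vector of differences $P(b_j)-Q(b_j)$, and put

$$d(P,Q)=\|\langle P-Q\rangle\|_2,\qquad \psi[P,Q]=\sum_j\psi\big(P(b_j)-Q(b_j)\big).$$

In a common adapted basis, take coordinatewise maxima, minima and convex combinations. This defines $P\vee Q$, $P\wedge Q$ and $[P,Q]_\tau$, whose level sets at $t$ are

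$$P_t\cap Q_t,\qquad P_t+Q_t,\qquad \sum_{(1-\tau)a+\tau b\le t}P_a\cap Q_b.$$

So these operations are monotone and do not depend on the basis.

**Lemma 5 (contraction).** *Suppose a map $T$ between spaces of degree functions is monotone, commutes with adding constants, and preserves dimension and volume. Then $\psi[TP,TQ]\le\psi[P,Q]$ for all convex $\psi$. In particular, $T$ does not increase any symmetric norm of $\langle P-Q\rangle$.*

*Proof.* Equality holds for affine $\psi$. For $\psi(x)=(x-t)_+$ we have $\psi[P,Q]=\operatorname{vol}(P\vee(Q+t))-\operatorname{vol}(Q+t)$, and monotonicity gives $TP\vee T(Q+t)\le T(P\vee(Q+t))$. These cases generate all convex functions on a finite set. The last assertion is the standard consequence of majorization. ∎

**Flags.** A chain of subspaces $(U_j)$ from $0$ to $M$ sends a subspace $V$ to $\operatorname{gr}V=\bigoplus_j(V\cap U_j)/(V\cap U_{j-1})$. Applying this to level sets gives a map as in Lemma 5. For a complete flag, we view the result as a real vector $\rho P$.

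The vector $\rho P-\rho Q$ equals $\langle P-Q\rangle$ in two cases: when the flag comes from a common adapted basis, and when it contains all level sets of $P$. Using such a flag, we see that every symmetric norm of $\langle P-Q\rangle$ obeys the triangle inequality.

Let $Z=[Q,S]_{1/2}$, and form a flag by ordering a common adapted basis of $Q,S$ by $Z$-degree. For every $P$, the parallelogram law and Lemma 5 give

$$2d(P,Z)^2+\tfrac12d(Q,S)^2=\|\rho P-\rho Q\|_2^2+\|\rho P-\rho S\|_2^2\le d(P,Q)^2+d(P,S)^2.\tag{1}$$

Thus degree functions form a CAT(0) space with geodesics $[P,Q]_\tau$. We use four standard facts about such spaces [BH99, II.2.2, II.2.4, II.2.11, II.3.10].

- The distance between two geodesics is a convex function of the parameter.
- If $Q$ is the point of a segment nearest to $Z$, then the angle at $Q$ between $Z$ and the segment is at least $\pi/2$.
- A quadrilateral whose four angles are at least $\pi/2$ bounds a convex Euclidean rectangle.
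- An ultralimit of CAT(0) spaces is CAT(0).

### 2.3 Jumps

From now on, $M=\mathbb K^\Omega$ for a finite set $\Omega$, and functions on $\Omega$ act by multiplication. A function is *Boolean* if its values lie in $\mathbb F_2$.

**Definition 6 (jumps).** Given $P$ and a function $h$, let $P^h(v)=\max(P(v),P(hv))$. The *jumps* of $h$ are the positive entries of $\langle P^h-P\rangle$. Let $N_h(t)$ be the number of jumps larger than $t$, and let $E(h)$ be their total sum.

Equivalently, $N_h(t)$ is the least codimension of a subspace on which $P(hv)\le P(v)+t$. Hence

$$N_{g+h}(t)\le N_g(t)+N_h(t),\qquad N_{gh}(s+t)\le N_g(s)+N_h(t),\tag{2}$$

$$\dim\frac{hP_s+P_{s+t}}{P_{s+t}}\le N_h(t),\qquad E(h)=\int_0^\infty N_h(t)\,dt=\int_{\mathbb R}\dim\frac{hP_s+P_s}{P_s}\,ds.\tag{3}$$

## 3 Small formulas make small jumps

**Lemma 7 (key lemma).** *There is a $\gamma\in(0,1/2)$ with the following property. Let $P$ be any degree function, and let $G$ be a formula whose leaves are Boolean functions $g$ satisfying $N_g(t)\le\kappa/t^4$ for all $t>0$. Then, for all $t>0$,*

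$$N_G(t)\le C\kappa\,|G|^{2-\gamma}/t^4.$$

We postpone its proof to Sections 4 and 5 and first deduce Theorem 2.

**The space of shifts.** Let $\Omega=\{0,1\}^{rm}$, with $r$ large. For an integer $j\ge0$, let $V_j$ be spanned by the multilinear monomials with at most $(m-1)/2+j$ variables from each block. Put $\mu=\dim V_0=2^{r(m-1)}$ and $T=\lfloor\sqrt m/(2r)\rfloor$. Every binomial coefficient $\binom mi$ is at most $2^m/\sqrt m$, so

$$\dim V_T\le\mu(1+2T/\sqrt m)^r\le3\mu.$$

**Lemma 8 (majorities fill the space).** *The space $\sum_{S\subseteq[r]}V_0\prod_{i\in S}\mathrm{Maj}(x^i)$ has dimension $2^r\mu$.*

*Proof.* Consider one block, and suppose $q_0+q_1\mathrm{Maj}=0$, where $q_0,q_1$ have degree at most $(m-1)/2$. A multilinear polynomial of degree at most $j$ that vanishes on a Hamming ball of radius $j$ is zero. The ball $\{\mathrm{Maj}=0\}$ gives $q_0=0$, and then the ball $\{\mathrm{Maj}=1\}$ gives $q_1=0$. Take the tensor product over the blocks. ∎

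For a formula $G$ over $\mathbb F_2$ in $x,y$, let $\mathcal D(G)\subseteq M$ be the span of its derivatives at all leaves, evaluated at $y=0$. Applying the chain rule to Lemma 3 gives

$$\mathcal D(G)\subseteq\sum_{j=1}^tH_j\,\mathcal D(G_j),\tag{4}$$

where each $H_j$ is computed by a formula of size $O(|G|)$.

**Lemma 9 (small formulas do not).** *If $|G|\le m^{1+\gamma/2}+1$, then $\dim(\mathcal D(G)V_0)\le C\mu$.*

*Proof.* For $v\neq0$, let $P(v)$ be the minimum of $T$ and $\min\{j:v\in V_j\}$. The jumps of a variable all equal 1. By (3), there are at most $\sum_{j<T}\dim(V_{j+1}/V_j)\le3\mu$ of them. Constants have no jumps. So Lemma 7 applies with $\kappa=3\mu$.

Let $\tau=\lfloor T/(4r)\rfloor$. We claim that, for a suitable constant $C'$, if $|G|=\ell\le2^j$ with $0\le j\le2r$, then

$$\mathcal D(G)V_0\subseteq V_{(j+1)\tau}+W\quad\text{for some }W\text{ with }\dim W\le C'\mu\,\ell^{2-\gamma}/\tau^4.$$

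Fix a large constant $R$. If $\ell\le R$, apply Lemma 7 and (3) to each of the $\ell$ derivatives.

Otherwise use (4) with $k=\ell/R$. The $O(R)$ inner formulas have size at most $2\ell/R\le2^{j-1}$. By induction, their exceptional spaces have total dimension at most

$$O(R)\cdot C'\mu(2\ell/R)^{2-\gamma}/\tau^4\le\tfrac12C'\mu\,\ell^{2-\gamma}/\tau^4.$$

Multiplying each by its multiplier from (4) does not increase its dimension. By Lemma 7 and (3), each multiplier maps $V_{j\tau}$ into $V_{(j+1)\tau}$ plus a space of dimension at most $C\mu\ell^{2-\gamma}/\tau^4$. The claim follows when $C'$ is large compared with $R$.

Finally, $\tau^4=\Theta(m^2/r^8)$, while $|G|^{2-\gamma}=O(m^{2-\gamma^2/2})$. Since $(2r+1)\tau<T$, the lemma follows. ∎

*Proof of Theorem 2.* A formula over $\mathbb Z$ reduces modulo 2, so it suffices to prove the general statement. Let $F$ compute $\Phi$. Each $\partial\Phi/\partial y_S(x,0)$ lies in $\mathcal D(F)$, so Lemma 8 gives $\dim(\mathcal D(F)V_0)\ge2^r\mu$. By Lemma 9, $|F|$ exceeds $k=m^{1+\gamma/2}$. Now (4) and Lemma 9 give

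$$2^r\mu\le C\mu\,|F|/k.$$

Hence $|F|=\Omega(m^{2+\gamma/2})$. Since $n=O(m\log m)$, any $\varepsilon<\gamma/2$ works. ∎

## 4 From any saving to a polynomial saving

We first prove Lemma 7 with $\gamma=0$, for arbitrary functions of the leaves. We then reduce Lemma 7 to a qualitative statement.

### 4.1 Projection toolkit

For a Boolean function $g$ and $\lambda\in\mathbb K\setminus\{0,1\}$, let $u_g=1+(\lambda-1)g$. This acts isometrically on degree functions by $(u_gP)(v)=P(u_gv)$. Call $P$ *$g$-split* if $g$ preserves its level sets, or equivalently if $u_gP=P$. If $P$ is split by several functions, then every function of them preserves its level sets. Define

$$\pi_gP=[P,u_gP]_{1/2}.$$

**Lemma 10 (normal form).** *The degree function $\pi_gP$ is $g$-split and does not depend on $\lambda$. The nonzero entries of $\langle P-\pi_gP\rangle$ are $\pm z/2$, with one pair for each jump $z$ of $g$.*

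*Proof.* If $P$ is not $g$-split, choose $v$ maximizing $z=P(gv)-P(v)>0$. Choose a functional $\phi$ with $\phi(gv)=1$ that vanishes below degree $P(gv)$. By maximality, $\phi\circ g$ vanishes below degree $P(v)$.

The space $\ker\phi\cap\ker(\phi\circ g)$ is a $g$-invariant complement to the plane spanned by $v,gv$. The two vanishing properties show that projection onto this plane does not increase $P$. By induction, $(M,P)$ is a direct sum of such planes and a $g$-split part.

On one plane, $P$ equals $P(v)$ on the line through $v$ and $P(v)+z$ elsewhere. The same holds for $u_gP$, with the different line through $u_g^{-1}v$. So the midpoint is constant on the nonzero vectors of the plane. ∎

The map $\pi_g$ satisfies Lemma 5 and commutes with every $u_h$. So it preserves being $h$-split, and it does not increase any symmetric norm of $\langle P-\pi_hP\rangle$.

For $\theta\ge0$, put $\psi_\theta(x)=(|x|-\theta)_+^2$ and

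$$\Psi_\theta(g)=\psi_\theta[P,\pi_gP]=\int_0^\infty(t-2\theta)_+N_g(t)\,dt,\qquad\sigma(g)=\Psi_0(g)=d(P,\pi_gP)^2.$$

If $Q$ is $g$-split, then

$$d(P,Q)^2\ge\sigma(g)+d(\pi_gP,Q)^2,\qquad\psi_\theta[P,Q]\ge\Psi_\theta(g).\tag{5}$$

The first inequality is (1). For the second, take a flag that is exact on $(P,u_gP)$. Write $\rho P-\rho(u_gP)$ as the sum of its two differences through $\rho Q$, and use convexity and Lemma 5.

**Lemma 11 (one projection).** *Let $\pi=\pi_g$, $a=d(P,\pi P)$ and $b=d(Q,\pi Q)$. Then*

$$d(P,\pi Q)^2\le d(P,Q)^2+2ab-b^2\le d(P,Q)^2+\sigma(g),\tag{6}$$

$$\psi_\theta[P,\pi Q]\le\psi_\theta[P,Q]+\int_0^1\!\!\int_0^1\sum_j\psi_\theta''(\xi_j)\,\alpha_j\beta_j\,d\tau\,d\tau'.\tag{7}$$

*Here $\xi,\alpha,\beta$ are rearrangements, depending on $\tau,\tau'$, of $\langle[P,\pi P]_\tau-[Q,\pi Q]_{\tau'}\rangle$, $\langle\pi P-P\rangle$ and $\langle\pi Q-Q\rangle$.*

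*Proof.* Along a geodesic, the chain of level sets changes only finitely often. So the square $[0,1]^2$ splits into rectangles, on each of which one basis is adapted to both geodesics. In that basis the degrees are affine in $\tau$ and $\tau'$, with slopes $\alpha_j$ and $\beta_j$. Integrating the mixed derivative shows that the double integral equals

$$\psi_\theta[P,\pi Q]-\psi_\theta[P,Q]+\big(\psi_\theta[\pi P,Q]-\psi_\theta[\pi P,\pi Q]\big).$$

The bracket is nonnegative by Lemma 5, which gives (7). For $\theta=0$, the bracket is at least $b^2$ by (5), and the integral is at most $2ab$. ∎

Suppose $f$ is a Boolean function of $g,g_1,\dots,g_p$. Start from $\pi_gP$ and apply the other projections in turn. Then (5), (7) and Cauchy–Schwarz give

$$\Psi_\theta(f)\le\Psi_\theta(g)+2\sum_i\sigma(g_i).\tag{8}$$

For a vector $\xi$ with absolute values $\xi_1^*\ge\xi_2^*\ge\cdots$, define the symmetric norm

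$$\|\xi\|=\max_j\,j^{-3/4}(\xi_1^*+\dots+\xi_j^*).$$

It is within a constant factor of $\max_jj^{1/4}\xi_j^*$. Write $\|P-Q\|=\|\langle P-Q\rangle\|$ and $\|g\|=\|P-\pi_gP\|$. Then $\|g\|^4$ is within a constant factor of $\sup_tt^4N_g(t)$.

**Lemma 12 (square-root law).** *Let $g_1,\dots,g_p$ be Boolean, and let $S^2=\sum_i\|g_i\|^2$. There is an $O$ split by all the $g_i$ with $\|P-O\|\le CS$. Every Boolean function $f$ of the $g_i$ has $\|f\|\le CS$.*

*Proof.* Let $Q_0=P$, $Q_i=\pi_{g_i}Q_{i-1}$ and $D=S+\max_i\|P-Q_i\|$. In the $i$th use of (7), we have $\|\xi\|\le2D$ and $\|\alpha\|,\|\beta\|\le\|g_i\|$. At most $(2D/\theta)^4$ entries of $\xi$ reach $\theta$ in absolute value. So the integrand is at most

$$2\|g_i\|^2\sum_{j\le(2D/\theta)^4}j^{-1/2}\le16\|g_i\|^2D^2/\theta^2.$$

Hence $\psi_\theta[P,Q_i]\le16S^2D^2/\theta^2$ for all $i$ and $\theta>0$. At most $16S^2D^2/\theta^4$ entries of $\langle P-Q_i\rangle$ therefore exceed $2\theta$ in absolute value. This gives $D\le S+C\sqrt{SD}$, so $D\le CS$.

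Take $O=Q_p$. Since $u_fO=O$, we have $2\|f\|=\|P-u_fP\|\le2\|P-O\|$. ∎

### 4.2 The reduction

An *instance of size $L$* consists of a degree function $P$, a number $\mu>0$, and a formula $F$ with $L$ Boolean leaves, such that:

1. every leaf $g$ has $N_g(t)\le\mu/(L^2t^4)$ for all $t>0$;
2. every $\mathbb K$-valued function of the leaves has at most $\mu$ jumps.

**Proposition 13 (some saving).** *The supremum of $\sigma(F)/\mu$ over instances of size $L$ tends to $0$ as $L\to\infty$.*

*Proof of Lemma 7 assuming Proposition 13.* Let $b(L)$ be the supremum of $\|F\|$ over all degree functions and all formulas with at most $L$ Boolean leaves, each of norm at most 1. Lemma 12 gives $b(L)\le C\sqrt L$. We first show that $b(L)=o(\sqrt L)$.

Suppose such a formula has $L$ leaves and $\|F\|\ge\eta\sqrt L$. Choose $t$ with $N_F(t)\ge\eta^4L^2/(Ct^4)$, and take $O$ from Lemma 12. In a common adapted basis of $P$ and $O$, define $P'$ by moving each $P$-degree toward the $O$-degree by $t/4$, stopping if it arrives. Write $N'$ for jump counts under $P'$.

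- Since $|P'-P|\le t/4$, we have $N'_F(t/2)\ge N_F(t)$.
- We have $P'=O$ on a subspace of codimension at most $CL^2/t^4$. So every function $h$ of the leaves has $N'_h(0)\le2CL^2/t^4$.
- Every leaf $g$ has $N'_g(s)\le2N_g(s)$. To see this, put $P^-=P+t/4$ and $P^+=O\vee(P-t/4)$. Then $P'\le P^\pm$, and the basis splits $M$ as $M^-\oplus M^+$ with $P'=P^\pm$ on $M^\pm$. If both components of $v$ lie in a subspace on which $g$ raises $P$ by at most $s$, then $P'(gv)\le P'(v)+s$.

So $P'/t$ gives an instance with $\mu=CL^2/t^4$ and $\sigma(F)\ge\eta^4\mu/C$. By Proposition 13, $L$ is bounded in terms of $\eta$. Thus $b(L)=o(\sqrt L)$.

For $L\ge R$, Lemma 3 and rescaling of degrees give $b(L)\le b(CR)\,b(2L/R)$. Fix a large $R$ with $b(CR)\le\frac12\sqrt{R/2}$. Iterating gives $b(L)\le CL^{1/2-\gamma/4}$ for some $\gamma\in(0,1/2)$, which is Lemma 7. ∎

## 5 Proof of Proposition 13

In this section, all dimensions, counts, volumes and sums over entries are divided by $\mu$, and norms are scaled accordingly. The *weight* $w$ of a set of leaves is its size divided by $L$. By Lemma 12, a Boolean function $g$ of leaves of total weight $w$ satisfies

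$$N_g(t)\le\min(1,Cw^2/t^4),\qquad\sigma(g)\le Cw,\qquad\Psi_\theta(g)\le Cw^2/\theta^2.\tag{9}$$

### 5.1 Warmup: long paths

**Lemma 14.** *Suppose a path computes $u\mapsto Au+B$, and its side inputs have total weight $w$ and individual weights at most $\eta$. Then $\sigma(A)+\sigma(B)\le Cw^{15/16}\eta^{1/16}$.*

*Proof.* By (9) we may assume $\eta\le w$. By rescaling degrees, we may assume $w=1$.

Cut the path into $O(1/\eta)$ segments of weight at most $\eta$, so that $A=\prod_iA_i$. Let $h=\sum_i\lambda_i(1+A_i)$, where the $\lambda_i\in\mathbb K$ are linearly independent over $\mathbb F_2$. Then $N_h(t)\le\min(1,C\eta/t^4)$, so $E(h)\le C\eta^{1/4}$.

The function $f=1+A$ is the indicator of $h\ne0$. For every subspace $V$, we therefore have $\dim fV=\dim hV$ and $hV\cap V\subseteq fV\cap V$. By (3), $E(A)=E(f)\le E(h)$. Thus $N_A(t)\le C\eta^{1/4}/t$. The same bound holds for the coefficient $A$ of every subpath.

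Now cut the path into $O(\eta^{-1/8})$ segments of weight at most $\eta^{1/8}$. Then $B=\sum_jA'_jB_j$, where $B_j$ belongs to the $j$th segment and $A'_j$ to the subpath above it. By (2) and (9),

$$N_B(2t)\le C\eta^{1/8}(t^{-1}+t^{-4}).$$

Combine each of these estimates with the bound $\min(1,C/t^4)$ and integrate against $t\,dt$. Both results are $O(\eta^{1/16})$. ∎

### 5.2 An extremal sequence

Let $c$ be the limit superior of the supremum in Proposition 13. It is finite by (9). Choose instances with $L\to\infty$ and $\sigma(F)\to c$. We must show that $c=0$.

Fix a nonprincipal ultrafilter. From now on, subformulas, degree functions and flags are sequences, with one term per instance. Numerical quantities are limits along the ultrafilter, and $o(1)$ means limit zero. The degree functions at bounded distance from $P$, identified when at distance zero, form a CAT(0) space.

Every degree function $Q$ built from $P$ by finitely many interpolations and maps $u_g$ is *tame*: $\langle Q-P\rangle$ has $O(1)$ nonzero entries, and $\|Q-P\|=O(1)$. This follows from (9) and the triangle inequality. The number of positive entries does obey the triangle inequality, because it is the least codimension of a subspace on which $Q\le P$.

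Let $J$ be a finite nonempty set of disjoint subformulas of $G$. The paths from $J$ to the root of $G$ form a tree, made of branching gates and at most $2|J|$ connecting paths. Call the coefficients $A,B$ of these paths the *connectors* of $J$. Then $G$ is a function of $J$ and its connectors.

**Lemma 15 (covering).** *Let $\delta,\beta>0$. Any finite set of disjoint subformulas of $G$ can be extended, by finitely many subformulas of weight at most $\delta$, to a set of disjoint subformulas whose connectors have total $\sigma$ at most $\beta$.*

*Proof.* List the maximal subformulas of weight at most $\delta$ that are disjoint from the given ones. Order them by weight, with limits $w_1\ge w_2\ge\cdots$. Since $\sum_iw_i\le1$, we have $Rw_R\to0$.

Add the first $R\ge2/\delta$ of them, or all of them if there are fewer, to obtain $J$. A subformula of weight above $\delta$ that is disjoint from the given ones contains a listed subformula of weight above $\delta/2$, which is in $J$. So every side input of a connecting path is a listed subformula outside $J$. By Lemma 14 and Hölder's inequality, the connectors have total $\sigma$ at most $C(|J|w_R)^{1/16}$. Take $R$ large. ∎

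For subformulas $g_1,\dots,g_p$, write $u_i=u_{g_i}$ and $\pi_i=\pi_{g_i}$. Each $u_i$ may use its own parameter $\lambda_i$.

**Lemma 16 (boxes).** *Let $g_1,\dots,g_p$ be disjoint subformulas. Then $\sigma(g_i)=c\,w(g_i)$. The convex hull of the points $\prod_{i\in I}u_iP$, for $I\subseteq[p]$, is a Euclidean box with these vertices, with edge lengths $2\sqrt{\sigma(g_i)}$ and center $\pi_p\cdots\pi_1P$.*

*Proof.* A subformula of weight $w>0$ is itself an instance once degrees are divided by $\sqrt w$. Together with (9), this gives $\sigma(g)\le c\,w(g)$ for every subformula $g$.

Suppose $Q$ is split by all the $g_i$. Extend them inside $F$ by Lemma 15, and apply to $Q$ the projections for the new subformulas and the connectors. By (5) and (6),

$$c\le d(P,Q)^2+c\Big(1-\sum_iw(g_i)\Big)+\beta.$$

Since $\beta$ is arbitrary,

$$d(P,Q)^2\ge c\sum_iw(g_i)\ge\sum_i\sigma(g_i).\tag{10}$$

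The case $p=1$, $Q=\pi_1P$ proves the first assertion.

Assume inductively that $g_1,\dots,g_{p-1}$ give a box $K$ with center $O$. Put $a=\sqrt{\sigma(g_p)}$. The function $Q\mapsto d(Q,\pi_pQ)=\frac12d(Q,u_pQ)$ is convex on $K$ and equals $a$ at every vertex. Let $b$ be its value at $O$. Then (6), and (10) for $\pi_pO$, give $a^2\le2ab-b^2$. So $b=a$, and the function is constant on $K$.

We may assume $a>0$. For distinct $Q,Q'\in K$, inequality (5) shows that $Q$ is the point of the segment $QQ'$ nearest to $\pi_pQ$. So the quadrilateral $Q,Q',u_pQ',u_pQ$ has angle at least $\pi/2$ at $Q$. The same argument applies at its other corners, so it bounds a rectangle. Thus $(Q,\tau)\mapsto[Q,u_pQ]_\tau$ parametrizes an isometric copy of $K\times[0,2a]$, with center $\pi_pO$. ∎

### 5.3 Coordinates on a box

Write $P^\alpha$ for the point of the box with coordinates $\alpha\in[0,1]^p$.

**Lemma 17.** *There is a complete flag for which $\rho$ is an isometry on the box. Consequently, with $\zeta_i=\rho(u_iP)-\rho P$,*

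$$\Big\|\rho P^\alpha-\rho P-\sum_i\alpha_i\zeta_i\Big\|_2=o(1).$$

*Proof.* For a chain of subspaces, define the *defect*

$$\operatorname{def}(V,W)=\dim(\operatorname{gr}V\cap\operatorname{gr}W)-\dim(V\cap W)\ge0.$$

Passing to $\operatorname{gr}$ preserves the degrees of each of $Q,S$ and changes only their pairing. Hoeffding's covariance identity therefore gives

$$d(Q,S)^2-d(\operatorname{gr}Q,\operatorname{gr}S)^2=2\iint\operatorname{def}(Q_s,S_t)\,ds\,dt.\tag{11}$$

Call this the *loss* of the pair. Also put

$$\Delta(U,V,W)=\dim\frac{U\cap(V+W)}{(U\cap V)+(U\cap W)}.$$

This equals the inclusion–exclusion expression for $\dim(U+V+W)$ minus its true value. So $\Delta$ is symmetric and vanishes on coordinate subspaces. It has three further properties.

- (a) $\Delta(U,V,W)\le\dim(U/(U\cap V))$.
- (b) For any complete flag, $\Delta$ is at most the sum of the three pairwise defects. Indeed, passing to $\operatorname{gr}$ can only enlarge the triple intersection and shrink the triple sum.
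- (c) For a chain $(U_j)$, we have $\operatorname{def}(V,W)\le\sum_j\Delta(U_j,V,W)$. Indeed, the defect is the dimension of $\operatorname{gr}(V+W)/(\operatorname{gr}V+\operatorname{gr}W)$, whose $j$th piece is a quotient of the space defining $\Delta(U_j,V,W)$.

*One refinement.* Let $Z,Q,S$ lie in the box. The inequality in (1) is then an equality in the limit. So the flag used there has loss $o(1)$ on all three pairs. We claim that

$$\iiint\Delta(Z_a,Q_s,S_t)\,da\,ds\,dt=o(1).$$

For fixed $R$, the region where $a,s,t$ lie within $R$ of each other contributes $o(1)$, by (b) and (11). Elsewhere, apply (a) to the smallest and largest levels. Tameness gives $\sum_j(\xi_j-x)_+=O(x^{-3})$ for each of the difference vectors $\xi$. So this region contributes $O(\int_R^\infty x\cdot x^{-3}\,dx)=O(1/R)$. The claim follows.

Fix $\delta>0$, and take the chain of spaces $Z_a$ with $a$ in a uniformly shifted copy of $\delta\mathbb Z$. By (c) and (11), its expected loss on $(Q,S)$ is $o(1)$. One shift works for any fixed finite set of pairs. On each graded piece, the degrees of $Z$ vary by at most $\delta$.

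*Iterating.* Let $K_0$ be the set of vertices, and let $K_{j+1}$ consist of $K_j$ and all midpoints of its pairs. If the distances within $K_{j+1}$ have been preserved, then by (1) the image of each such midpoint is within $o(1)$ of the true midpoint. The norm bounds persist by Lemma 5. So the argument above applies again, and the next refinement preserves the distances within $K_j$.

Start from $K_{2^p}$ and refine once for each vertex. The composite is $\operatorname{gr}$ for a single chain, on whose pieces the degrees of every vertex vary by at most $\delta$.

Complete this chain to a flag. On one piece, the differences $\xi_j$ between two vertices lie within $2\delta$ of their mean $\bar\xi$, and the mean is preserved. So the further loss is at most $\sum_j\xi_j(\xi_j-\bar\xi)\le2\delta\sum_j|\xi_j|$. Over all pieces this is $O(\delta)$.

Since $\delta$ is arbitrary, the flags minimizing the total loss on pairs of vertices have loss $o(1)$. Finally, a 1-Lipschitz map from a box to Hilbert space that is isometric on the vertices is affine and isometric. To check this at a convex combination of vertices, compare its weighted mean squared distance to the vertices with their variance. ∎

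For this flag, define

$$D(Q,S)=\operatorname{vol}(Q\vee S)-\sum\max(\rho Q,\rho S)\ge0.$$

For $Q,S$ in the box and every real $t$,

$$D(Q,S+t)=\sum(\langle Q-S\rangle-t)_+-\sum(\rho Q-\rho S-t)_+=o(1).\tag{12}$$

Indeed, the integral over $t$ is half the loss. For $t\ge0$, tameness shows that the expression decreases at rate at most $O(1)$, so it vanishes pointwise. For $t<0$, exchange $Q$ and $S$.

**The joint law.** View $(\zeta_1,\dots,\zeta_p)$ as a list of points in $\mathbb R^p$, one per coordinate. Let $\nu$ be the vague limit of their counting measures on $\mathbb R^p\setminus\{0\}$.

By (12) and Lemma 17, the entries of $\langle P^\alpha-P^{\alpha'}\rangle$ have, away from zero, the limiting distribution of $(\alpha-\alpha')\cdot\zeta$ under $\nu$. By tameness, $\nu$ is finite, and we may pass to the limit in sums of continuous functions that are $O(x^2)$.

These projections determine the function $\omega\mapsto\int(e^{i\omega\cdot\zeta}-1)\,d\nu$, and hence determine $\nu$. All directions already occur in the simplex spanned by $P,\pi_1P,\dots,\pi_pP$. This simplex does not depend on the parameters $\lambda_i$, so neither does $\nu$. Applying $u_i^{-1}$ gives the box with parameter $\lambda_i^{-1}$ and reverses its $i$th coordinate. Hence *$\nu$ is invariant under changing the sign of any coordinate.*

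### 5.4 Product gates

Let $f=g_1g_2$ be a gate, and let $\nu$ be the joint law of its children. Their box has an $f$-split center at squared distance $\sigma(g_1)+\sigma(g_2)=\sigma(f)$ from $P$. By (5), this center is $Z=\pi_fP$.

**Lemma 18.** *The region $\{\zeta_1>\zeta_2>0\}$ has $\nu$-measure zero.*

*Proof.* Fix $z_1>z_2>0$, and put

$$b=\max(z_1/2,z_2),\qquad X=P\vee(u_1P-z_1)\vee(u_2P-z_2).$$

If $v\in X_t$, then $P(v)\le t$ and $P(g_iv)\le t+z_i$. Let $v'=(1+g_2)v$. Since $fv'=0$, we have $Z(v')\le P(v')\le t+b$.

Suppose also that $Z(g_1v')\le t+b$. From $fv=g_1v+g_1v'$ we get

$$v=u_f^{-1}v''+(\lambda-1)u_f^{-1}g_1v',\qquad\text{where }P(v'')\le t+z_1.$$

Expand in a basis adapted to $P$ and $u_fP$. Each basis vector occurring in $v$ has $P$-degree at most $t$. If it occurs in the first summand, its $u_fP$-degree is at most $t+z_1$. Otherwise it occurs in the second summand, which has $Z$-degree at most $t+b$. In both cases its $Z$-degree is at most $t+b$. So $v\in Z_{t+b}$.

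The extra assumption holds on a subspace of $X_t$ of codimension at most $\dim((g_1Z_{t+b}+Z_{t+b})/Z_{t+b})$. Integrating over $t$ gives

$$\sum(\langle Z-X\rangle-b)_+\le E_Z(g_1),$$

where $E_Z$ denotes the sum of the jumps under $Z$. Now $Z$ is tame and lies at distance $o(1)$ from a $g_1$-split point. So these jumps number $O(1)$, and their squares sum to $o(1)$. Hence $E_Z(g_1)=o(1)$, and Lemma 5 gives

$$\sum(\rho Z-\rho X-b)_+=o(1).\tag{13}$$

It remains to identify $\rho X$. For any $Q_1,Q_2,Q_3$, we have $(Q_1\wedge Q_2)\vee Q_3\le(Q_1\vee Q_3)\wedge(Q_2\vee Q_3)$. Since $\operatorname{vol}(Q\vee S)+\operatorname{vol}(Q\wedge S)=\operatorname{vol}Q+\operatorname{vol}S$, it follows that

$$\operatorname{vol}(Q_1\vee Q_2\vee Q_3)\le\operatorname{vol}(Q_1\vee Q_3)+\operatorname{vol}(Q_2\vee Q_3)-\operatorname{vol}((Q_1\wedge Q_2)\vee Q_3).$$

For real vectors this is an equality. Moreover, $\rho(Q_1\wedge Q_2)$ is at $\ell_1$ distance $D(Q_1,Q_2)$ from $\min(\rho Q_1,\rho Q_2)$. Therefore

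$$\big\|\rho(Q_1\vee Q_2\vee Q_3)-\max_i\rho Q_i\big\|_1\le\sum_{i<j}D(Q_i,Q_j).$$

Apply this to $X$. By (12) and Lemma 17, equation (13) yields

$$\int\Big(\tfrac12(\zeta_1+\zeta_2)-\max(0,\zeta_1-z_1,\zeta_2-z_2)-b\Big)_+\,d\nu=0.$$

The integrand is positive near $(z_1,z_2)$, so this point is outside the support of $\nu$. ∎

**Lemma 19.** *Every gate $f$ with children $g_1,g_2$ satisfies $\Psi_\theta(f)\le\Psi_\theta(g_1)+\Psi_\theta(g_2)$.*

*Proof.* For a sum gate, this follows from (2). For a product gate, $\Psi_\theta(f)=\int\psi_\theta((\zeta_1+\zeta_2)/2)\,d\nu$. So it suffices to show that $\nu$ is supported on the axes.

*Approximating $\nu$.* Apply Lemma 15 inside each $g_j$, with $\beta=\delta$, to get a set $J_j$ of subformulas of weight at most $\delta$. Let $O_j$ be the center of its box, so that $d(P,O_j)^2\le\sigma(g_j)$.

Applying the projections for the connectors gives a $g_j$-split point $O'_j$. By (6), $d(O_j,O'_j)^2\le\delta$ and $d(P,O'_j)^2\le\sigma(g_j)+\delta$. By (5), $d(O_j,\pi_jP)\le2\sqrt\delta$.

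Let $\tilde\nu_\delta$ be the joint law of $J_1\cup J_2$. Let $\nu_\delta$ be its image under $Y_j=\sum_{i\in J_j}\zeta_i$, for $j=1,2$. As $\delta\to0$, the triangle $P,O_1,O_2$ converges to the triangle $P,\pi_1P,\pi_2P$.

The sorted vector $\langle Q-S\rangle$ is 1-Lipschitz in $Q$, as a flag through the level sets of $S$ shows, and likewise in $S$. Hence

$$\int(1-\cos\omega\cdot\zeta)\,d\nu_\delta\longrightarrow\int(1-\cos\omega\cdot\zeta)\,d\nu\qquad\text{for all }\omega\in\mathbb R^2.$$

The measures are symmetric, and these integrals are at most $C|\omega|^2$. Fourier inversion against smooth test functions gives $\nu_\delta\to\nu$ vaguely on $\mathbb R^2\setminus\{0\}$.

*The central limit theorem.* Suppose $\nu(|\zeta_1|,|\zeta_2|>a)>0$ for some $a>0$. Then the same set has $\nu_\delta$-measure at least some $\eta>0$ for all small $\delta$.

Under $\tilde\nu_\delta$, condition on all the magnitudes $|\zeta_i|$. By sign symmetry, $Y_1$ and $Y_2$ are independent sums with uniformly random signs. Their variances $v_1,v_2$ satisfy $\int v_j\,d\tilde\nu_\delta\le C$. Chebyshev's inequality gives

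$$\int\min(1,v_1/a^2)\,\min(1,v_2/a^2)\,d\tilde\nu_\delta\ge\eta.$$

The part where some $v_j<1/R$ contributes at most $C/(Ra^4)$. The part where some $v_j>R$ contributes at most $C/R$. By (9), the part where some $|\zeta_i|>\delta^{1/8}$ has measure at most $C\sqrt\delta$, because the squared weights sum to at most $\delta$.

Fix $R$ large. For all small $\delta$, a set of measure at least $\eta/2$ remains. On it, $v_1,v_2\in[1/R,R]$, and every summand is at most $\delta^{1/8}$ in magnitude. By the Berry–Esseen theorem, $(Y_1,Y_2)$ then lies in $[3,4]\times[1,2]$ with probability bounded away from zero.

So this compact set has positive $\nu$-measure, contradicting Lemma 18. ∎

### 5.5 Finishing the proof

Fix $\theta>0$. Lemma 15 gives a set $J$ of disjoint subformulas of $F$, each of weight at most $\delta$, whose connectors have total $\sigma$ at most $\beta$. Apply Lemma 19 at the finitely many branching gates, and (8) along the connecting paths. With (9), this gives

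$$\Psi_\theta(F)\le\sum_{g\in J}\Psi_\theta(g)+2\beta\le C\delta/\theta^2+2\beta.$$

Since $\delta$ and $\beta$ are arbitrary, $\Psi_\theta(F)=0$. Therefore

$$c=\sigma(F)\le\Psi_\theta(F)+2\theta E(F)\le C\theta.$$

Letting $\theta\to0$ gives $c=0$. This proves Proposition 13, and with it Lemma 7 and Theorem 2. ∎

## 6 Conclusion

### 6.1 A plan towards Boolean formulas

Lemma 7 holds for unrestricted Boolean formulas. Formal computation enters only through the gradient, where the chain rule makes the outer function linear. A Boolean proof would need an information-theoretic substitute for this step, showing that an inner function with small jumps conveys only $O(1)$ useful bits about the table.

**Conjecture 20.** *The Boolean function computed by $\mathsf{ML}$ requires formulas of size $n^{2+\Omega(1)}$ over the full binary basis.*

### 6.2 Further directions

**Other fields.** Over $\mathbb F_3$, a product of $L$ signs has typical jumps of order $\sqrt L$, so the key lemma fails. Extending Theorem 2 requires a way to handle long products of nowhere-zero factors.

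**The exponent.** Any admissible $\gamma$ in Lemma 7 gives a lower bound of $n^{2+\gamma/2-o(1)}$. A quantitative proof of Proposition 13 would make this exponent explicit.
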